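\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{Co}{Corollary}
\newtheorem{Qu}{Question}
\newenvironment{Pf}{\par\noindent{\it Proof.} }{\hfill$\square$\par\medskip}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Critical point wetting in the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A solid wall exposed to a saturated vapor may carry only microscopic
droplets of liquid, or it may be covered by a thick liquid film.
These are the regimes of partial and complete wetting, and a balance of
surface free energies decides between them.
Cahn (1977) argued that the film must appear as the critical point is
approached, however weakly the wall prefers the liquid.
His reason was that the liquid--vapor tension should vanish faster than
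the difference between the two wall tensions.

The simplest microscopic setting for this problem is the Ising model in a
half-space, with coupling $J$ and a field $K$ on the boundary layer.
Fr\"ohlich and Pfister (1987) showed that wetting is complete exactly when
$K$ reaches a threshold $K_w(\beta)$, and that $K_w\le J$.
A wall with $K<J$ is partially wet at low temperatures.
In two dimensions the exact solution of Abraham (1980) shows that it
becomes completely wet on heating.
Whether this happens in three dimensions is Question~2 of the review by
Miracle-Sol\'e (2006).

Later work has dealt with low temperatures.
Basuev (2007) and Alexander {\it et al.}\ (2010) studied the layering
transitions that should precede complete wetting.
Lacoin (2018) located the transition in the solid-on-solid (SOS)
approximation, where its existence is due to Chalker (1982).
Chen {\it et al.}\ (2024) proved logarithmic repulsion of the Ising
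interface for $K=J$.
A survey is given by Ioffe and Velenik (2018).
To our knowledge, in dimensions $d\ge3$, complete wetting has not been
proved for any $K<J$ at any temperature below the critical one.

We prove that in every dimension $d\ge2$, and throughout the coexistence
region,
\[
K_w(\beta)<J\,m^*(\beta),
\]
where $m^*$ is the spontaneous magnetization.
Since $m^*$ tends to zero at the critical point, every wall with $0<K<J$
undergoes a wetting transition.
This answers the question and establishes Cahn's prediction for the Ising
model.
A sharper form of the bound also gives the leading behavior of the wetting
line at low temperatures: for $d=3$,
\[
2\beta(J-K_w)=e^{-8\beta J}+O(e^{-12\beta J}).
\]

We begin with the definitions and the known facts that will be used.
We then prove two correlation inequalities, the second of which is a
nonlinear form of the Simon--Lieb inequality.
The bounds on $K_w$ are derived from them.
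The last two topics are the low temperature regime and walls of a more
general kind.

\section{Surface tensions and magnetizations}

Let ${\cal L}=\mathbb{Z}^d$, $d\ge2$, and
${\cal L}'=\{i\in{\cal L}: i_d\ge0\}$, and write $e=(0,\dots,0,1)$.
We use the boxes
\[
\Lambda=\{i\in{\cal L}: |i_1|,\dots,|i_{d-1}|\le L,\ |i_d|\le M\},
\qquad \Lambda'=\Lambda\cap{\cal L}'.
\]
The layer $\Sigma=\{i\in\Lambda: i_d=0\}$ has $N=(2L+1)^{d-1}$ sites.
The spins $\sigma_i=\pm1$ interact through a nearest neighbor coupling
$J>0$, at an inverse temperature $\beta$ larger than the critical value
$\beta_c$.

Let $Z^+$ be the partition function in $\Lambda$ with all exterior spins
equal to $1$.
Let $Z^\pm$ be the one with exterior spins equal to $1$ in ${\cal L}'$ and
to $-1$ elsewhere.
The system with a wall has the hamiltonian
\begin{equation}
H^{\rm w}(\sigma)=-J\sum_{\av{i,j}}\sigma_i\sigma_j
-K\sum_{i\in\Sigma}\sigma_i,\qquad K\ge0,
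\end{equation}
the first sum being over the bonds of ${\cal L}'$ that meet $\Lambda'$.
Fixing the spins of ${\cal L}'\setminus\Lambda'$ to $1$ or to $-1$ defines
the partition functions $Z^{{\rm w}+}$ and $Z^{{\rm w}-}$.
The limiting states are $\mu^{{\rm w}+}$ and $\mu^{{\rm w}-}$, and
$m^{{\rm w}\pm}(K)=\mu^{{\rm w}\pm}(\sigma_0)$.
The interfacial tension and the difference of the wall tensions are
\begin{equation}
\tau^\pm=\lim_{L\to\infty}\lim_{M\to\infty}\frac1{\beta N}
\ln\frac{Z^+}{Z^\pm},\qquad
\Delta\tau(K)=\lim_{L\to\infty}\lim_{M\to\infty}\frac1{\beta N}
\ln\frac{Z^{{\rm w}+}}{Z^{{\rm w}-}}.
\label{tensions}
\end{equation}

\begin{Th}\label{FP}
These limits exist, and
\begin{equation}
\Delta\tau(K)=\int_0^K\big(m^{{\rm w}+}(s)-m^{{\rm w}-}(s)\big)\,ds
\ \le\ \tau^\pm,
\end{equation}
with equality for $K\ge J$.
The integrand is nonnegative and nonincreasing.
Where it vanishes, $\mu^{{\rm w}+}=\mu^{{\rm w}-}$.
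\end{Th}

This theorem is due to Fr\"ohlich and Pfister (1987); see also Section~4 of
Miracle-Sol\'e (2006).
The wetting field is defined by
\[
K_w(\beta)=\min\{K\ge0:\Delta\tau(K)=\tau^\pm\}.
\]
Wetting is partial for $K<K_w$ and complete for $K\ge K_w$.
Theorem~\ref{FP} gives
\begin{equation}
\tau^\pm/2\le K_w\le J.
\label{old}
\end{equation}
It also shows that $\mu^{{\rm w}-}=\mu^{{\rm w}+}$ for $K>K_w$.
The negative phase imposed at infinity is then invisible at any finite
distance from the wall.

By a {\it ferromagnet} $(b,h)$ on a finite set $V$ we mean the probability
measure on $\{-1,1\}^V$ with weight
\[
\exp\Big(\sum_{\{i,j\}\subset V}b_{ij}\sigma_i\sigma_j
+\sum_{i\in V}h_i\sigma_i\Big),\qquad b_{ij}\ge0,\quad h_i\ge0.
\]
By the Griffiths inequalities (see Kelly and Sherman, 1968), each
$\av{\sigma_i}$ is nonnegative and nondecreasing in all couplings and
fields.
Thus it can only decrease when another site is deleted together with its
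bonds, and only increase when a spin is frozen to $1$.

Three magnetizations will enter the bounds.
Take the Ising model in the cube $Q_R=\{-R,\dots,R\}^d$, $R\ge2$, with
exterior spins equal to $1$.
Let $m^*_R$ be the expectation of $\sigma_0$.
Let $\hat m_R$ be this expectation when the site $e$ is deleted, and
$m^s_R$ its value when all sites of ${\cal L}\setminus{\cal L}'$ are
deleted.
As $R\to\infty$ these quantities decrease to limits which satisfy
\begin{equation}
m^s\le\hat m\le m^*<1.
\end{equation}
Here $m^*$ is the spontaneous magnetization, $\hat m$ is the magnetization
next to a vacancy, and $m^s$ is the magnetization at a free surface.

\section{Correlation inequalities}

Both inequalities of this section come from one identity for two copies of
a system.
Duplicated spins are a classical tool (Ginibre, 1970; Lebowitz, 1974).
The identity is a version, in spin variables, of conditioning on a cluster
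of two random currents (Griffiths {\it et al.}, 1970; Aizenman, 1982).

Given couplings $b_{ij}\ge0$ and $U\subset V$, put
\[
w_U(\sigma)=\exp\sum_{\{i,j\}\subset U}b_{ij}\sigma_i\sigma_j.
\]
For two configurations $\sigma,\sigma'$, let $\chi_C$ be $1$ if
$\sigma'_i=-\sigma_i$ for all $i\in C$, and $0$ otherwise.

\begin{Le}\label{dup}
Fix $a\in V$.
For each $C\subset V$ containing $a$ there is a polynomial $P_C$, with
nonnegative coefficients and variables indexed by $C$, such that
\begin{equation}
(\sigma'_a-\sigma_a)\,w_V(\sigma)\,w_V(\sigma')
=\sum_{C\ni a}\chi_C\,P_C(-\sigma)\,
w_{V\setminus C}(\sigma)\,w_{V\setminus C}(\sigma').
\label{identity}
\end{equation}
\end{Le}

\begin{Pf}
Let $p_{ij}(s)=\cosh 2b_{ij}-1+s_is_j\sinh2b_{ij}$.
This polynomial is even and has nonnegative coefficients, and
\[
e^{b_{ij}(\sigma_i\sigma_j+\sigma'_i\sigma'_j)}
=1+{\bf 1}\{\sigma_i\sigma'_i=\sigma_j\sigma'_j\}\,p_{ij}(\sigma).
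\]
Expand the product over all pairs as a sum over graphs on $V$.
Group the graphs according to the vertex set $C$ of the component of $a$.
The edges outside $C$ are unconstrained, and their sum restores
$w_{V\setminus C}(\sigma)w_{V\setminus C}(\sigma')$.
The indicators on the edges inside $C$ say that $\sigma_i\sigma'_i$ is
constant on $C$.
Since $\sigma'_a-\sigma_a=-2\sigma_a{\bf 1}\{\sigma_a\sigma'_a=-1\}$,
we obtain (\ref{identity}) with
\[
P_C(s)=2s_a\sum_{G}\prod_{\{i,j\}\in G}p_{ij}(s),
\]
where $G$ runs over the connected graphs with vertex set $C$.
\end{Pf}

\begin{Th}\label{centered}
In any ferromagnet, if $A\subset V$ and $t_i\ge\av{\sigma_i}$ for all
$i\in A$, then
\begin{equation}
\Big\langle\prod_{i\in A}(t_i-\sigma_i)\Big\rangle\ge0.
\end{equation}
\end{Th}

For $t_i=\av{\sigma_i}$ this says that the centered moments alternate in
sign.
The case of two sites is a Griffiths inequality, and the case of three is
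the GHS inequality (Griffiths {\it et al.}, 1970).
We need it for sets of any size.

\medskip
\begin{Pf}
Write $F_A=\prod_{i\in A}(t_i-\sigma_i)$.
We use induction on $|A|$, for all ferromagnets at once.
The case $A=\emptyset$ is trivial.
Choose $a\in A$ and put $B=A\setminus\{a\}$. Then
\[
\av{F_A}=(t_a-\av{\sigma_a})\av{F_B}
+\big(\av{\sigma_a}\av{F_B}-\av{\sigma_aF_B}\big).
\]
The first term is nonnegative by the induction hypothesis.
The second is the expectation of $(\sigma'_a-\sigma_a)F_B(\sigma)$ for two
independent copies.
Insert (\ref{identity}).
When $\chi_C=1$ the field terms $h_i(\sigma_i+\sigma'_i)$ vanish on $C$,
and the sums inside and outside $C$ factorize.
With $s=-\sigma$ on $C$, the second term equals
\[
\sum_{C\ni a}\Big(\frac{Z_{V\setminus C}}{Z_V}\Big)^2
\av{F_{B\setminus C}}_{V\setminus C}
\sum_{s\in\{-1,1\}^C}P_C(s)\prod_{i\in B\cap C}(t_i+s_i).
\]
Here $Z_U$ and $\av{\cdot}_U$ are the partition function and the
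expectation when the sites outside $U$ are deleted.

As $t_i\ge0$, the polynomial summed over $s$ has nonnegative coefficients.
Each monomial sums to $0$ or to $2^{|C|}$, so this sum is nonnegative.
For $i\in B\setminus C$ we have
$t_i\ge\av{\sigma_i}\ge\av{\sigma_i}_{V\setminus C}$.
Hence $\av{F_{B\setminus C}}_{V\setminus C}\ge0$ by the induction
hypothesis.
\end{Pf}

The next theorem tells us which fields are enough to make up for a loss of
couplings.
Let $(b,h)$ and $(b',h')$ be two ferromagnets on $V$, with expectations
$\av{\cdot}$ and $\av{\cdot}'$, and suppose that $b'_{ij}\le b_{ij}$ for
all pairs.
Fix $a\in V$.
For $x\in V$, let $\av{\cdot}^{x}$ refer to the ferromagnet with fields
$h$, couplings $b_{ij}-b'_{ij}$ on the pairs that contain $a$ or $x$, and
couplings $b_{ij}$ on the other pairs.

\begin{Th}\label{comparison}
If
\begin{equation}
\av{\sigma_x}^{x}\le\tanh h'_x\quad\hbox{for all }x\in V,
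\label{hyp}
\end{equation}
then $\av{\sigma_a}\le\av{\sigma_a}'$.
\end{Th}

\begin{Pf}
Put $t_i=\tanh h'_i\in[0,1)$, and let $w'_U$ be built from the couplings
$b'$.
Define
\[
W(\sigma)=\exp\Big(\sum_{\{i,j\}}(b_{ij}-b'_{ij})\sigma_i\sigma_j
+\sum_ih_i\sigma_i\Big).
\]
Up to a positive factor, $\av{\sigma_a}'-\av{\sigma_a}$ is
\[
\sum_{\sigma,\sigma'}(\sigma'_a-\sigma_a)\,w'_V(\sigma)\,w'_V(\sigma')\,
W(\sigma)\prod_{i\in V}(1+t_i\sigma'_i).
\]
Apply Lemma~\ref{dup} with the couplings $b'$, and fix $C$.
On $C$ we have $\sigma'=-\sigma$.
The sum over $\sigma'$ outside $C$ gives a positive constant.
What remains is
\begin{equation}
\sum_\sigma w'_{V\setminus C}(\sigma)\,W(\sigma)\;
P_C(-\sigma)\prod_{i\in C}(1-t_i\sigma_i),
\label{term}
\end{equation}
and it suffices to show that this is nonnegative.

The product $w'_{V\setminus C}W$ is the weight of a ferromagnet on $V$.
Its fields are $h$.
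Its couplings are $b_{ij}-b'_{ij}$ on the pairs that meet $C$, and $b_{ij}$
on the others.
If $x\in C$, then $\{a,x\}\subset C$, so these couplings are at most those
of $\av{\cdot}^x$.
By (\ref{hyp}), the magnetization of this ferromagnet at each $x\in C$ is
at most $t_x$.

Next, $P_C(-\sigma)$ is a nonnegative combination of the monomials
$\prod_{i\in X}(-\sigma_i)$, $X\subset C$.
Since $\sigma_i^2=1$,
\[
-\sigma_i(1-t_i\sigma_i)=t_i-\sigma_i,\qquad
1-t_i\sigma_i=(1-t_i^2)+t_i(t_i-\sigma_i).
\]
Therefore $P_C(-\sigma)\prod_{i\in C}(1-t_i\sigma_i)$ is a nonnegative
combination of the products $\prod_{i\in A}(t_i-\sigma_i)$ with
$A\subset C$.
Theorem~\ref{centered} shows that (\ref{term}) is nonnegative.
\end{Pf}

To first order in the fields, Theorem~\ref{comparison} yields the
inequality of Simon (1980) and Lieb (1980).
The linear inequality would not suffice below, where $\av{\sigma_a}$
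differs from $1$ by an amount exponentially small in the area of the wall.
Related upper bounds on the magnetization were obtained by Thompson (1971)
for mean field theory, by Krinsky (1975) for the Bethe approximation, and
by Siu (1984) and Vigfusson (1985) for cluster approximations.
The following special case is of Bethe type.

\begin{Co}\label{star}
Suppose that $h_a=0$, and let $m^0_i$ be the magnetization at $i$ when $a$
is deleted. Then
\[
\artanh\av{\sigma_a}\le\sum_{i\ne a}\artanh\big(m^0_i\tanh b_{ai}\big).
\]
\end{Co}

\begin{Pf}
Take $b'=b$ on the pairs containing $a$, and $b'=0$ elsewhere.
Take $h'_a=0$, and $\tanh h'_i=m^0_i$ for $i\ne a$.
Then (\ref{hyp}) holds with equality.
In the primed system the spins $\sigma_i$, $i\ne a$, can be summed one by
one, and each leaves a field $\artanh(m^0_i\tanh b_{ai})$ at $a$.
\end{Pf}

\section{The wetting transition}

We can now prove the main result, which sharpens both sides of (\ref{old}).

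\begin{Th}\label{main}
For every $d\ge2$ and $\beta>\beta_c$,
\begin{align}
\tanh\beta K_w&\le\hat m\,\tanh\beta J,\label{upper}\\
\tanh(\beta\tau^\pm/2)&\le m^s\,\tanh\beta K_w.\label{lower}
\end{align}
In particular, $K_w<Jm^*$.
\end{Th}

The idea for (\ref{upper}) is to merge the upper boundary of $\Lambda$ into
a single spin $\sigma_a$.
Its expectation then measures the free energy of the interface, because
\begin{equation}
\artanh\av{\sigma_a}=\frac12\ln\frac{Z(\sigma_a=1)}{Z(\sigma_a=-1)}.
\label{ratio}
\end{equation}
Theorem~\ref{comparison} lets us replace the whole lower half of the box by
a wall field.

\medskip
\begin{Pf}
Fix $R\ge2$ and take $L,M>R$.
Let $\Sigma_R$ be the set of $x\in\Sigma$ with
$|x_1|,\dots,|x_{d-1}|\le L-R$.
For such $x$ the cubes $x+Q_R$ and $x-e+Q_R$ lie in $\Lambda$.
Moreover $|\Sigma\setminus\Sigma_R|/N\to0$ as $L\to\infty$.
Define $K_R\in[0,J]$ by $\tanh\beta K_R=\hat m_R\tanh\beta J$.

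Let $V=\Lambda\cup\{a\}$, where $a$ is a new site.
Let $\nu_i$ be the number of bonds joining $i\in\Lambda$ to the exterior of
$\Lambda$.
The nonzero parameters of the first ferromagnet are
\[
\begin{array}{ll}
b_{ij}=\beta J&\hbox{for nearest neighbors }i,j\in\Lambda,\\
b_{ai}=\beta J\nu_i&\hbox{for }i\in\Lambda',\\
h_i=\beta J\nu_i&\hbox{for }i\in\Lambda\setminus\Lambda'.
\end{array}
\]
Then $Z(\sigma_a=1)=Z^+$.
Reversing the spins in $\Lambda$ shows that $Z(\sigma_a=-1)=Z^\pm$.

For the second ferromagnet take $b'=b$ on the pairs contained in
$\Lambda'\cup\{a\}$, and $b'=0$ on all other pairs.
We choose $h'$, and check (\ref{hyp}), in three cases.

(i) Let $x=a$ or $x\in\Lambda'\setminus\Sigma$.
In $\av{\cdot}^x$ the site $x$ has no coupling and no field, so we may take
$h'_x=0$.

(ii) Let $x\in\Sigma$.
In $\av{\cdot}^x$ the site $x$ has no field and is coupled only to
$y=x-e$.
Summing over $\sigma_x$ gives $\av{\sigma_x}^x=m_y\tanh\beta J$, where
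$m_y$ is the magnetization at $y$ in $(b,h)$ with $a$ and $x$ deleted.
If $x\in\Sigma_R$, imposing the value $1$ on all spins outside $y+Q_R$
shows that $m_y\le\hat m_R$, and we take $h'_x=\beta K_R$.
If $x\notin\Sigma_R$, we use $m_y\le1$ and take $h'_x=\beta J$.

(iii) Let $x\in\Lambda\setminus\Lambda'$.
The couplings and the field at $x$ add up to at most $2d\beta J$, so
$h'_x=2d\beta J$ will do.
These sites are decoupled in the second ferromagnet and do not affect
$\av{\sigma_a}'$.

Thus $\av{\sigma_a}\le\av{\sigma_a}'$.
Given $\sigma_a=\pm1$, the second ferromagnet on $\Lambda'$ is the wall
system with boundary condition $\pm1$ and field $K_R$, except that the
field is $J$ on $\Sigma\setminus\Sigma_R$.
Changing it to $K_R$ at one site alters the logarithm of a partition
function by at most $\beta J$.
By (\ref{ratio}),
\[
\ln\frac{Z^+}{Z^\pm}\le
\ln\frac{Z^{{\rm w}+}}{Z^{{\rm w}-}}\bigg|_{K=K_R}
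+2\beta J\,|\Sigma\setminus\Sigma_R|.
\]
Taking the limits (\ref{tensions}) gives $\tau^\pm\le\Delta\tau(K_R)$.
By Theorem~\ref{FP} this is an equality, so $K_w\le K_R$.
Letting $R\to\infty$ proves (\ref{upper}).

For (\ref{lower}) take instead $V=\Lambda'\cup\{a\}$, with $a$ now
representing the wall.
It is joined to each site of $\Sigma$ by a coupling $\beta K$.
The bonds in $\Lambda'$ have coupling $\beta J$, and the boundary condition
$1$ on ${\cal L}'\setminus\Lambda'$ supplies the fields.
Then $Z(\sigma_a=1)=Z^{{\rm w}+}$ and, by spin reversal,
$Z(\sigma_a=-1)=Z^{{\rm w}-}$.
When $a$ is deleted, the magnetization at each $x\in\Sigma_R$ is at most
$m^s_R$.
Corollary~\ref{star} gives
\[
\frac12\ln\frac{Z^{{\rm w}+}}{Z^{{\rm w}-}}
\le N\artanh(m^s_R\tanh\beta K)+\beta K\,|\Sigma\setminus\Sigma_R|.
\]
Hence $\tanh(\beta\Delta\tau(K)/2)\le m^s\tanh\beta K$, and we set $K=K_w$.

Finally, $0<m^*<1$ and the strict concavity of $\tanh$ give
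\[
\hat m\tanh\beta J\le m^*\tanh\beta J<\tanh(\beta Jm^*),
\]
so that $K_w<Jm^*$.
\end{Pf}

The consequence for a given substrate is the following.

\begin{Th}\label{cahn}
For every $d\ge2$, $K_w(\beta)\to0$ as $\beta\downarrow\beta_c$.
For each $0<K<J$ there are $\beta_c<\beta_1\le\beta_2<\infty$ such that
wetting is complete, with $\mu^{{\rm w}-}=\mu^{{\rm w}+}$, for
$\beta_c<\beta<\beta_1$, and partial for $\beta>\beta_2$.
\end{Th}

\begin{Pf}
It is known that $m^*(\beta)\to0$ as $\beta\downarrow\beta_c$.
This is due to Yang (1952) for $d=2$, to Aizenman and Fern\'andez (1986)
for $d\ge4$, and to Aizenman {\it et al.}\ (2015) for $d=3$.
By Theorem~\ref{main}, $K_w\to0$ as well.
Thus $K>K_w$ near $\beta_c$, and the two states coincide there.
The last assertion was already known: since $\tau^\pm\to2J$ as
$\beta\to\infty$, (\ref{old}) gives $K_w\to J$.
\end{Pf}

For $d>4$ one has $m^*\le C(\beta-\beta_c)^{1/2}$
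(Aizenman and Fern\'andez, 1986).
Hence $K_w\le CJ(\beta-\beta_c)^{1/2}$, which is the power predicted for
the wetting line by mean field theory (Nakanishi and Fisher, 1982).

Eliminating $K_w$ between the two bounds of Theorem~\ref{main} also gives
information on the free interface.

\begin{Co}
For every $d\ge2$ and $\beta>\beta_c$, we have $\tau^\pm\le2Jm^*m^s$.
\end{Co}

\begin{Pf}
By (\ref{upper}), (\ref{lower}) and concavity,
$\tanh(\beta\tau^\pm/2)\le m^sm^*\tanh\beta J\le\tanh(\beta Jm^sm^*)$.
\end{Pf}

This improves the bound $\tau^\pm\le2J(m^*)^2$ of Bricmont {\it et al.}\
(1980).
In mean field theory $\tau^\pm$, $m^*$ and $m^s$ vanish with the exponents
$3/2$, $1/2$ and $1$, so the two sides of the new bound are then of the
same order.

\section{Low temperatures}

Put $\zeta=e^{-2\beta J}$ and $u_w=2\beta(J-K_w)$.
Wetting is complete when $2\beta(J-K)\le u_w$.
For the SOS model Chalker (1982) proved that $u_w\ge-\ln(1-\zeta^4)$, and
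Lacoin (2018) proved equality at low temperatures.
Miracle-Sol\'e (2006) suggested that a bound similar to Chalker's should
hold for the three-dimensional Ising model when $\beta$ is large.
We obtain one for all $\beta>\beta_c$.

\begin{Th}\label{low}
For every $d\ge2$ and $\beta>\beta_c$,
\begin{equation}
u_w\ge\ln\frac{1+\zeta^{2d-2}}{1+\zeta^{2d}}.
\label{chalker}
\end{equation}
For $d=3$ there is a constant $c$ such that, for $\beta$ large enough,
\begin{equation}
\zeta^4-\zeta^6+\tfrac92\zeta^8-c\,\zeta^{10}
\ \le\ u_w\ \le\ \zeta^4+c\,\zeta^6.
\label{series}
\end{equation}
\end{Th}

\begin{Pf}
We use the elementary equivalence, for $x,y,z\ge0$,
\begin{equation}
\tanh z\le\tanh x\,\tanh y
\quad\Longleftrightarrow\quad
e^{-2z}\ge\frac{e^{-2x}+e^{-2y}}{1+e^{-2x-2y}}.
\label{equiv}
\end{equation}
Define $\hat K$ by $\tanh\beta\hat K=\hat m\tanh\beta J$, and put
$v=e^{-2\beta\hat K}$.
Then $v\ge\zeta$, and (\ref{upper}) reads $e^{u_w}\ge v/\zeta$.

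Apply Corollary~\ref{star}, with $a=0$, to the system that defines
$\hat m_R$, $R\ge3$.
There the origin has $2d-1$ neighbors.
For each such neighbor $i$, restoring the site $e$ and freezing the spins
outside $i+Q_{R-1}$ gives $m^0_i\le\hat m_{R-1}$, by lattice symmetry.
As $R\to\infty$ we get $\hat m\le\tanh((2d-1)\beta\hat K)$.
Multiplying by $\tanh\beta J$ and using (\ref{equiv}),
\[
v\ge\phi(v),\qquad
\phi(v)=\frac{\zeta+v^{2d-1}}{1+\zeta v^{2d-1}}.
\]
Since $\phi$ is increasing and $v\ge\zeta$, we have $v\ge\phi(\zeta)$,
which gives (\ref{chalker}).

A second iteration gives $v\ge\phi(\phi(\zeta))$.
For $d=3$ put $\rho=\phi(\zeta)^5=\zeta^5(1+5\zeta^4+O(\zeta^6))$. Then
\[
u_w\ge\ln(1+\rho/\zeta)-\ln(1+\zeta\rho)
=\zeta^4-\zeta^6+\tfrac92\zeta^8+O(\zeta^{10}).
\]

For the other side of (\ref{series}) we use the convergent low temperature
expansion of the surface tension in $d=3$ (Bricmont {\it et al.}, 1979).
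It begins with
\[
\beta\tau^\pm=2\beta J-2\zeta^4+O(\zeta^6),
\]
the term $2\zeta^4$ coming from a unit cube attached above or below the
flat interface.
A site of the free surface has five neighbors, so $m^s\le\tanh5\beta J$.
From (\ref{lower}) and (\ref{equiv}),
\[
1+2\zeta^4+O(\zeta^6)=\frac{e^{-\beta\tau^\pm}}{\zeta}
\ge\frac{e^{u_w}+\zeta^4}{1+\zeta^6e^{u_w}}.
\]
Solving for $e^{u_w}$ gives $e^{u_w}\le1+\zeta^4+O(\zeta^6)$.
\end{Pf}

For comparison, (\ref{old}) gives only $0\le u_w\le2\zeta^4+O(\zeta^6)$.
The right side of (\ref{series}) agrees with the position of the first
layering line found by Basuev (2007) and Alexander {\it et al.}\ (2010).
The latter authors also derived, by a formal expansion, a series for the
conjectured wetting line.
It starts with $-\ln(1-\zeta^4)-\zeta^6+4\zeta^8$, which coincides with the
left side of (\ref{series}) through order $\zeta^8$.

\section{General walls}

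Complete wetting near the critical point does not depend on the orientation
of the wall, nor on the couplings within the boundary layer.
Let ${\bf n}$ be a unit vector with $n_d>0$, and now let
${\cal L}'=\{i\in{\cal L}: i\cdot{\bf n}\ge0\}$.
Let $S$ be the set of sites of ${\cal L}'$ that have a neighbor outside
${\cal L}'$.
In the wall system, let the field $K$ act on $S$, and give the bonds with
both ends in $S$ an arbitrary coupling $J_s\ge0$.

Define $\tau({\bf n})$ and $\Delta\tau({\bf n})$ by (\ref{tensions}), with
$N$ replaced by the area $N/n_d$.
The first limit exists (Messager {\it et al.}, 1992).
For the second we take lower limits.
Partial wetting means $\Delta\tau({\bf n})<\tau({\bf n})$.

\begin{Th}
If $\tanh\beta K>m^*(\beta)$, then $\Delta\tau({\bf n})\ge\tau({\bf n})$
for every such ${\bf n}$ and every $J_s\ge0$.
\end{Th}

\begin{Pf}
Choose $R$ with $m^*_R\le\tanh\beta K$.
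Call $x\in\Lambda$ exceptional if $|x\cdot{\bf n}|\le1$ and
$x+Q_R\not\subset\Lambda$.
When $M$ is large compared with $L$ there are $O(L^{d-2})$ such sites.
In the four partition functions, remove the bonds that join exceptional
sites to the exterior of $\Lambda$.
At the exceptional sites of $S$, change the wall field to $2dJ$.
The logarithms change by $O(L^{d-2})$, which does not affect the limits.
The remaining bonds that leave $\Lambda$ have coupling $J$ and do not join
${\cal L}'$ to its complement.

Define $(b,h)$ and $b'$ as in the proof of (\ref{upper}), with $\nu_i$
counting only these remaining bonds.
The one change is that $b'_{ij}=\beta\min(J,J_s)$ on the bonds inside
$S\cap\Lambda$.
Cases (i) and (iii) of that proof apply with $S\cap\Lambda$ in place of
$\Sigma$.
If $x\in S$ is exceptional, then $\av{\sigma_x}^x\le\tanh2d\beta J$, and we
take $h'_x=2d\beta J$.
For the other $x\in S\cap\Lambda$ we have $x+Q_R\subset\Lambda$.
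Hence $\av{\sigma_x}^x\le m^*_R$, and we take $h'_x=\beta K$.

Theorem~\ref{comparison} gives $\av{\sigma_a}\le\av{\sigma_a}'$.
If $J_s>J$, raising the surface couplings to $\beta J_s$ can only increase
$\av{\sigma_a}'$.
The claim now follows from (\ref{ratio}).
\end{Pf}

For a given $K>0$, a single interval of temperatures below the critical one
therefore excludes partial wetting on all these walls.

Several points remain open.
The bound $K_w<Jm^*$ need not give the true critical exponent in low
dimensions.
For $d=2$, for example, $K_w$ vanishes with exponent $1/2$ and $m^*$ with
exponent $1/8$.
The method does not determine the order of the wetting transition, and it
does not address the roughening transition.
Nor does it exclude several passages between partial and complete wetting
in the interval $[\beta_1,\beta_2]$ of Theorem~\ref{cahn}.
These would be ruled out by a positive answer to the following question.

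\begin{Qu}
Is $K_w(\beta)$ an increasing function of $\beta$ when $d\ge3$?
\end{Qu}

\section{Further reading}

\parskip 6pt
\parindent 0pt
\small

Abraham, D.B. (1980)
Solvable model with a roughening transition for a planar Ising ferromagnet.
{\it Physical Review Letters} 44, 1165--1168.

Aizenman, M. (1982)
Geometric analysis of $\phi^4$ fields and Ising models.
{\it Communications in Mathematical Physics} 86, 1--48.

Aizenman, M., Duminil-Copin, H., and Sidoravicius, V. (2015)
Random currents and continuity of Ising model's spontaneous magnetization.
{\it Communications in Mathematical Physics} 334, 719--742.

Aizenman, M. and Fern\'andez, R. (1986)
On the critical behavior of the magnetization in high-dimensional Ising
models. {\it Journal of Statistical Physics} 44, 393--454.

Alexander, K.S., Dunlop, F., and Miracle-Sol\'e, S. (2010)
Layering in the Ising model.
{\it Journal of Statistical Physics} 141, 217--241. arXiv:0911.2105.

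Basuev, A.G. (2007)
Ising model in half-space: a series of phase transitions in low magnetic
fields. {\it Theoretical and Mathematical Physics} 153, 1539--1574.

Bricmont, J., Lebowitz, J.L., and Pfister, C.E. (1979)
Non-translation invariant Gibbs states with coexisting phases III:
analyticity properties.
{\it Communications in Mathematical Physics} 69, 267--291.

Bricmont, J., Lebowitz, J.L., and Pfister, C.E. (1980)
On the surface tension of lattice systems.
{\it Annals of the New York Academy of Sciences} 337, 214--223.

Cahn, J.W. (1977)
Critical point wetting. {\it Journal of Chemical Physics} 66, 3667--3672.

Chalker, J.T. (1982)
The pinning of an interface by a planar defect.
{\it Journal of Physics A} 15, L481--L485.

Chen, J., Gheissari, R., and Lubetzky, E. (2024)
Logarithmic delocalization of low temperature 3D Ising and Potts interfaces
above a hard floor. arXiv preprint.

Fr\"ohlich, J. and Pfister, C.E. (1987)
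Semi-infinite Ising model I, II.
{\it Communications in Mathematical Physics} 109, 493--523; 112, 51--74.

Ginibre, J. (1970)
General formulation of Griffiths' inequalities.
{\it Communications in Mathematical Physics} 16, 310--328.

Griffiths, R.B., Hurst, C.A., and Sherman, S. (1970)
Concavity of magnetization of an Ising ferromagnet in a positive external
field. {\it Journal of Mathematical Physics} 11, 790--795.

Ioffe, D. and Velenik, Y. (2018)
Low-temperature interfaces: prewetting, layering, faceting and
Ferrari--Spohn diffusions.
{\it Markov Processes and Related Fields} 24, 487--537. arXiv:1611.00658.

Kelly, D.G. and Sherman, S. (1968)
General Griffiths' inequalities on correlations in Ising ferromagnets.
{\it Journal of Mathematical Physics} 9, 466--484.

Krinsky, S. (1975)
Bethe--Peierls approximation as upper bound on magnetization of Ising
model. {\it Physical Review B} 11, 1970.

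Lacoin, H. (2018)
Wetting and layering for solid-on-solid I: identification of the wetting
point and critical behavior.
{\it Communications in Mathematical Physics} 362, 1007--1048.

Lebowitz, J.L. (1974)
GHS and other inequalities.
{\it Communications in Mathematical Physics} 35, 87--92.

Lieb, E.H. (1980)
A refinement of Simon's correlation inequality.
{\it Communications in Mathematical Physics} 77, 127--135.

Messager, A., Miracle-Sol\'e, S., and Ruiz, J. (1992)
Convexity properties of the surface tension and equilibrium crystals.
{\it Journal of Statistical Physics} 67, 449--470.

Miracle-Sol\'e, S. (2006)
Statistical mechanics of interfaces.
In: Fran\c coise, J.-P., Naber, G.L., and Tsou, S.T. (eds.)
{\it Encyclopedia of Mathematical Physics}, vol.~5, pp 55--63.
Elsevier, Oxford. Posted on arXiv in June 2012.

Nakanishi, H. and Fisher, M.E. (1982)
Multicriticality of wetting, prewetting, and surface transitions.
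{\it Physical Review Letters} 49, 1565--1568.

Simon, B. (1980)
Correlation inequalities and the decay of correlations in ferromagnets.
{\it Communications in Mathematical Physics} 77, 111--126.

Siu, B.B. (1984)
{\it Upper bounds on the magnetization of ferromagnetic Ising models}.
Ph.D. thesis, California Institute of Technology.

Thompson, C.J. (1971)
Upper bounds for Ising model correlation functions.
{\it Communications in Mathematical Physics} 24, 61--66.

Vigfusson, J.O. (1985)
New upper bounds for the magnetization in ferromagnetic one-component
systems. {\it Letters in Mathematical Physics} 10, 71--77.

Yang, C.N. (1952)
The spontaneous magnetization of a two-dimensional Ising model.
{\it Physical Review} 85, 808--816.

\end{document}
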